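\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cvn}[theorem]{Convention}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Dv}{\mathrm{Div}}
\newcommand{\len}[1]{\lVert #1\rVert}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}

\title{Weak rank rigidity for unpinched groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a group unpinched if removing a point from any of its asymptotic cones leaves quasi-convex components. We prove that a finitely generated unpinched group has linear divergence or contains a Morse element. Since linear divergence implies being unpinched, this characterises the groups of linear divergence. The theorem applies to every group quasi-isometric to a space with a navigable path system, with no invariance assumption, and so extends the weak rank rigidity theorem of Dru\c{t}u, Spriano and Zbinden. It also applies to coarse median groups, asymptotically CAT(0) groups and groups with the falsification by fellow traveller property. All these groups are Morse local-to-global and have a polynomial gap above linear divergence. In the Morse case we obtain acylindrical hyperbolicity when a navigable path system or a coarse median is preserved. For a group with an arbitrary bounded quasi-geodesic combing, we show that either all asymptotic cones have cut-points or none does.
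\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-positive curvature tends to leave two options: some direction behaves as it would in negative curvature, or there is flatness around every direction. The prototype is the Rank Rigidity Theorem for Hadamard manifolds \cite{Ba,BS}. For a finitely generated group, the first option becomes the existence of a Morse element. The second becomes linear divergence, which by \cite{DMS} means that no asymptotic cone has a cut-point. \emph{Weak rank rigidity} is the assertion that one of the two occurs.

It fails in general, since there are torsion groups with cut-points in an asymptotic cone \cite{OOS}. For CAT(0) groups the question was raised in \cite[Question 6.10]{BD} and settled in \cite{KR,PSZ}. The most general result so far is due to Dru\c{t}u, Spriano and Zbinden \cite[Theorem 1.1]{DSZ}. It concerns groups acting properly and coboundedly on a geodesic space with a path system that is navigable, undirected and invariant. From the path system they build hyperbolic spaces on which the group acts, and in the Morse case they also obtain acylindrical hyperbolicity.

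We show that weak rank rigidity needs neither a path system nor any other structure preserved by the group. It can fail only in the presence of the following feature of asymptotic cones.

\begin{definition}
A point $m$ of a geodesic metric space $Y$ is a \emph{pinch point} if some component $U$ of $Y\setminus\{m\}$ is not quasi-convex, that is, if there is no $C$ such that all $x,y\in U$ are joined in $U$ by a path of length at most $Cd(x,y)$. A geodesic space, or a finitely generated group, is \emph{unpinched} if none of its asymptotic cones has a pinch point.
\end{definition}

Trees and normed spaces have no pinch points. Every point of a circle is one, and so is the point obtained by collapsing the boundary of a Euclidean half-plane. The constant $C$ may depend on the cone, on $m$ and on $U$. Pinch points are preserved by bi-Lipschitz homeomorphisms, so being unpinched is invariant under quasi-isometries.

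\subsection{Main theorem and applications}

\begin{theorem}[Weak rank rigidity, Section~\ref{sec:wrr}]\label{thmi:main}
Let $G$ be a finitely generated unpinched group that is not virtually cyclic. Then exactly one of the following holds.
\begin{enumerate}
\item $G$ has linear divergence, and no asymptotic cone of $G$ has a cut-point.
\item $G$ contains a Morse element and a stable free subgroup of rank two, all its asymptotic cones have cut-points, and its divergence is at least $n^{1+c}$ for some $c>0$.
\end{enumerate}
\end{theorem}

The hypothesis is necessary for the first alternative, which gives a statement about all groups.

\begin{corollary}\label{cori:char}
An infinite finitely generated group has linear divergence if and only if it is unpinched and contains no Morse element.
\end{corollary}

The hypothesis is also easy to check.

\begin{theorem}[Section~\ref{sec:examples}]\label{thmi:examples}
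A geodesic space is unpinched if it is quasi-isometric to one of the following:
\begin{enumerate}
\item a geodesic space with a navigable path system;
\item a coarse median space \cite{Bo}, of any rank;
\item a graph with the falsification by fellow traveller property \cite{NS};
\item a geodesic space each of whose asymptotic cones is bi-Lipschitz equivalent to a space with a conical geodesic bicombing, for instance an asymptotically CAT(0) space \cite{Kar}.
\end{enumerate}
\end{theorem}

In (1) the path system need not be undirected, and the space need not carry a group action. When it carries an action as in \cite{DSZ}, a Morse element in a quasi-isometric group could already be found by combining \cite{DSZ} and \cite{RST}. Likewise, the strong coarse median groups of \cite{PZ} act on injective spaces and hence fall under \cite{DSZ}. To our knowledge, weak rank rigidity is new for each of the four classes as a whole.

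If the structure is invariant, we also get acylindrical hyperbolicity.

\begin{theorem}[Section~\ref{sec:ah}]\label{thmi:ah}
Let $G$ be a finitely generated group that is not virtually cyclic. Assume that $G$ acts properly and coboundedly on a geodesic space preserving a navigable path system, or that $G$ has an invariant coarse median. Then $G$ has linear divergence or is acylindrically hyperbolic.
\end{theorem}

Theorems~\ref{thmi:main}, \ref{thmi:examples} and \ref{thmi:ah} together contain \cite[Theorem 1.1]{DSZ}, and their proofs do not use it. In classes (1) and (2), the bound $n^{1+c}$ improves to $n^2$ even without invariance (Corollary~\ref{cor:quadratic}).

\subsection{The Morse property in unpinched spaces}

We measure how much a quasi-geodesic contracts at each distance from it, using the contraction function of \cite{ACGH}. The main step is a self-improvement property: in an unpinched space, good contraction over a range of distances forces contraction twice as good at the next distance (Proposition~\ref{prop:key}). It yields the following extension of \cite[Corollary 1.11]{DSZ}.

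\begin{theorem}[Section~\ref{sec:global}]\label{thmi:mltg}
Every unpinched geodesic space has the Morse local-to-global property.
\end{theorem}

Homogeneity of asymptotic cones, exploited as in \cite{DS}, then turns a single cut-point into a periodic path to which the self-improvement applies. No hyperbolic space is constructed, and properness of the action plays no role (Theorem~\ref{thm:cobounded}).

\subsection{Bounded combings}

One would like weak rank rigidity for all groups with a bounded quasi-geodesic combing, a class containing the automatic and the semihyperbolic groups. We prove the part of the dichotomy that concerns asymptotic cones.

\begin{theorem}[Section~\ref{sec:combings}]\label{thmi:combing}
Let $G$ be a finitely generated group with a bounded quasi-geodesic combing. Either $G$ has linear divergence, or $\Dv(n)/n\to\infty$ and every asymptotic cone of $G$ has cut-points.
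\end{theorem}

The results of this kind in \cite[Section 4.4]{DSZ} require navigability, which is established there for geodesic combings and quasi-consistent bicombings.

Two natural statements are not proved here. We do not know whether a Morse element always exists in the second case of Theorem~\ref{thmi:combing}; a counterexample would have a pinch point. We also do not know whether every group in the second case of Theorem~\ref{thmi:main} is acylindrically hyperbolic.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects elementary estimates. Section~\ref{sec:global} contains the self-improvement and globalization theorems. Section~\ref{sec:wrr} proves the dichotomies, Section~\ref{sec:examples} treats the examples, and Section~\ref{sec:ah} deals with acylindrical hyperbolicity.

\section{Preliminaries}\label{sec:prelim}

\begin{cvn}
The space $X$ is geodesic and all actions are by isometries. A path $p$ has endpoints $p^-,p^+$ and length $\len p$. When asymptotic cones are in use, limits, $O$ and $o$ estimates, and the words ``almost all'' refer to the ultrafilter.
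\end{cvn}

\subsection{Asymptotic cones and divergence}

We write $\Con(X,o_n,d_n)$ for the asymptotic cone with basepoints $o_n$ and scaling sequence $d_n\to\infty$. It is geodesic, so the components of its open subsets are connected by rectifiable paths. Paths of length $O(d_n)$ starting $O(d_n)$--close to $o_n$ have a limit path in the cone.

Conversely, let $p$ be a path from $(x_n)$ to $(y_n)$ in the cone. Inscribe a fine polygon in $p$ and join representatives of its vertices by geodesics. This gives paths $p_n$ from $x_n$ to $y_n$, called \emph{lifts} of $p$. The limit of $\len{p_n}/d_n$ is finite and at most $\len p$, and the limit path lies in as small a neighbourhood of $p$ as we wish.

Fix a small $\delta_0>0$ and a large $\eps_0$. The \emph{divergence} $\Dv(n)$ is the supremum, over points $a,b,c$ with $d(a,b)\le n$, of the infimal length of a path from $a$ to $b$ avoiding the ball of radius $\delta_0d(c,\{a,b\})-\eps_0$ around $c$. A finitely generated group has linear divergence if and only if none of its asymptotic cones has a cut-point \cite[Lemma 3.17]{DMS}.

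\subsection{Quasi-geodesics}

A \emph{$(\la,\ka)$--quasi-geodesic} is a $1$--Lipschitz map $\gamma$ from a closed interval to $X$ with
\[
d(\gamma(s),\gamma(t))\ge |s-t|/\la-\ka .
\]
A quasi-geodesic in the usual sense, or a local one, is put in this form by joining its consecutive integer points by geodesics and slowing down by a fixed factor. This changes all constants in a controlled way. We say $\gamma$ is \emph{$M$--Morse} if every $(K,\ka')$--quasi-geodesic from $\gamma(s)$ to $\gamma(t)$ lies in the $M(K,\ka')$--neighbourhood of $\gamma[s,t]$. A group element is \emph{Morse} if its orbits are at finite Hausdorff distance from a bi-infinite Morse quasi-geodesic.

Let $\gamma$ be a $(\la,\ka)$--quasi-geodesic. The \emph{height} of $x\in X$ is $h(x)=d(x,\gamma)$, and a \emph{foot} of $x$ is a parameter $t$ with $d(x,\gamma(t))=h(x)$. For $r>0$, let $\theta_\gamma(r)$ be the least non-negative number such that
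\[
|s-t|\le\theta_\gamma(r)\,r
\]
whenever $h(x)=r$, $d(x,y)\le r/2$, and $s,t$ are feet of $x,y$. By the triangle inequality, such feet always satisfy
\begin{equation}\label{eq:apriori}
|s-t|\le\la(3r+\ka).
\end{equation}

By \cite[Theorem 1.4]{ACGH}, if $\gamma$ is $M$--Morse then there is a sublinear function $\rho$, depending only on $M$, such that nearest points to $x$ and $y$ are $\rho(h(x))$--close whenever $d(x,y)\le h(x)$. Hence
\begin{equation}\label{eq:acgh}
\theta_\gamma(r)\to0\text{ as }r\to\infty,\text{ at a rate depending only on }M,\la,\ka.
\end{equation}

\begin{lemma}\label{lem:sum}
Let $p$ be a rectifiable path along which $h>0$ and $\theta_\gamma(h)\le\Theta$. If $s,t$ are feet of $p^-,p^+$, then $|s-t|\le\Theta\,(3\len p+h(p^-))$.
\end{lemma}

\begin{proof}
Put $z_0=p^-$. Let $z_{i+1}$ be the point at arc length $h(z_i)/2$ after $z_i$, and stop at $p^+$ when there is no such point. Feet of $z_i$ and $z_{i+1}$ differ by at most $\Theta h(z_i)$. The numbers $h(z_i)$ for the complete steps add up to at most $2\len p$. For the last step, $h(z_i)\le h(p^-)+\len p$.
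\end{proof}

\begin{lemma}\label{lem:exc}
Let $\beta$ be a $(K,R)$--quasi-geodesic segment with $R>0$, and assume that $\theta_\gamma(h)\le 1/(6K)$ at all points of $\beta$ of height at least $R$.
\begin{enumerate}
\item If $h\ge R$ along $\beta$, then $\len\beta\le 2K(2h(\beta^-)+h(\beta^+)+R)$.
\item If both endpoints of $\beta$ have height at most $R$, then $h\le5KR$ along $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\ell\ge\len\beta$ be the length of the domain of $\beta$. Lemma~\ref{lem:sum} gives
\[
\ell/K-R\le d(\beta^-,\beta^+)\le h(\beta^-)+h(\beta^+)+(3\ell+h(\beta^-))/(6K),
\]
and the bound follows. In (2), each excursion above height $R$ has length at most $8KR$ by (1), so it reaches height at most $R+4KR$.
\end{proof}

Suppose $\gamma$ is defined on $\R$ and $0<\delta\le1$. A \emph{$(\delta,T)$--detour} is a path from $\gamma(-T)$ to $\gamma(T)$ at distance at least $\delta T$ from $\gamma(0)$. For large $T$, the paths allowed in the definition of $\Dv(2T)$ for the points $\gamma(-T),\gamma(T),\gamma(0)$ are $(\delta_0/(2\la),T)$--detours.

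\begin{lemma}\label{lem:detour}
Let $\gamma\colon\R\to X$ be a $(\la,R)$--quasi-geodesic and let $0<R\le D\le\delta T/(4\la)$. Every $(\delta,T)$--detour has a subpath in $\{h\ge D\}$ whose endpoints have height $D$ and feet at least $\delta T$ apart.

In particular, if $0<\Theta\le1$ and $\theta_\gamma\le\Theta$ on $[\delta T/(4\la),\infty)$, then the detour has length at least $\delta T/(4\Theta)$.
\end{lemma}

\begin{proof}
If a point of the detour has height at most $D$, its feet $u$ satisfy $|u|\ge\delta T-D\ge3\delta T/4\ge3\la D$. Two such points with feet of opposite signs are at distance at least $6D-R-2D\ge3D$. So these points form two disjoint closed sets, according to the sign, and the detour runs from one set to the other. Take its subpath from the last visit to the first set until the next visit to the second.

For the last assertion take $D=\delta T/(4\la)$ and apply Lemma~\ref{lem:sum}.
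\end{proof}

Now let $\gamma_n$ be $(\la,\ka_n)$--quasi-geodesics defined at $0$, with $\ka_n=o(d_n)$. They converge in $Y=\Con(X,\gamma_n(0),d_n)$ to a bi-Lipschitz path $\gamma$ defined on a closed interval. If $z=(z_n)$ and $t_n$ is a foot of $z_n$, then $\gamma(\lim t_n/d_n)$ is a nearest point to $z$. So $h=d(\cdot,\gamma)$ is the limit of the rescaled heights.

\begin{lemma}\label{lem:hit}
Let $0<b\le\infty$, and assume that $\theta_{\gamma_n}(u_n)\to0$ whenever $0<\lim u_n/d_n<b$. If $z\in Y$ and $0<h(z)<b$, then all paths from $z$ to $\gamma$ inside $\{h<b\}$ first meet $\gamma$ at the same point.
\end{lemma}

\begin{proof}
For each $w\in Y$ choose a representative and feet $t_n$, and put $f(w)=\gamma(\lim t_n/d_n)$. By assumption, $f(w')=f(w)$ if $0<h(w)<b$ and $d(w,w')<h(w)/2$. So $f$ is constant along such a path until it first meets $\gamma$, say at $q$. Since $d(f(w),q)\le2d(w,q)$ for all $w$, we get $q=f(z)$.
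\end{proof}

\section{Globalization theorems}\label{sec:global}

\subsection{Self-improvement of contraction}

The next proposition is the only place where pinch points enter the proof of Theorem~\ref{thmi:main}.

\begin{proposition}\label{prop:key}
Let $X$ be unpinched. For every $\la\ge1$ there is $N\ge2$ with the following property. If $r\ge N$, if $\gamma$ is a $(\la,r/N)$--quasi-geodesic, and if
\[
\Theta:=\sup\{\theta_\gamma(u): r/N\le u\le r/2\}\le1/N,
\]
then $\theta_\gamma(r)\le\Theta/2$.
\end{proposition}

\begin{proof}
Suppose that for every $N=n\ge2$ there is a counterexample $r_n,\gamma_n,\Theta_n$. Then there are points $x_n$ of height $r_n$, points $y_n$ with $d(x_n,y_n)\le r_n/2$, and feet $s_n,t_n$ of $x_n,y_n$ with
\begin{equation}\label{eq:bad}
|s_n-t_n|>\Theta_nr_n/2 .
\end{equation}
Reparametrize so that $s_n=0$. Let $\gamma$ be the limit of the $\gamma_n$ in $Y=\Con(X,\gamma_n(0),r_n)$. Lemma~\ref{lem:hit} applies with $b=1/2$. Put $m=\gamma(0)$, $x=(x_n)$, $y=(y_n)$ and $t=\lim t_n/r_n$, which is finite by \eqref{eq:apriori}.

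Let $\alpha_n$ be a geodesic from $\gamma_n(s_n)$ to $x_n$, and $\beta_n$ one from $\gamma_n(t_n)$ to $y_n$. Every point of $\alpha_n$ has foot $s_n$, and every point of $\beta_n$ has foot $t_n$. Their limits satisfy $h(\alpha(u))=h(\beta(u))=u$.

Let $U$ be the component of $Y\setminus\{m\}$ containing $x$. It is quasi-convex with some constant $C\ge1$. Put $\eps=1/(20C)$. A path of length at most $1/10$ starting at $\alpha(\eps)$ stays at height at most $3/20$. Since $\alpha$ leads from $\alpha(\eps)$ to $\gamma$ at the point $m$, Lemma~\ref{lem:hit} gives:
\begin{equation}\label{eq:miss}
\text{a path in $U$ from $\alpha(\eps)$ of length at most $1/10$ does not meet $\gamma$.}
\end{equation}

A geodesic from $x$ to $y$ misses $\gamma$, and so do $\alpha$ and $\beta$ apart from their initial points. Hence all of these lie in $U$.

Suppose $t\ne0$. Then $U$ contains $\gamma(t)$, and therefore $\gamma(u)$ for all $u$ strictly between $0$ and $t$. For such $u$ with $|u|\le\eps$, quasi-convexity joins $\alpha(\eps)$ to $\gamma(u)$ in $U$ by a path of length at most $2C\eps=1/10$. This contradicts \eqref{eq:miss}. So $t=0$.

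It follows that $d(\alpha(\eps),\beta(\eps))\le2\eps$, and these two points are joined in $U$ by a path $p$ of length at most $1/10$. By \eqref{eq:miss} and compactness, the height along $p$ lies in $[\eta,3/20]$ for some $\eta>0$. Lift $p$ to paths $p_n$ from $\alpha_n(\eps r_n)$ to $\beta_n(\eps r_n)$. For almost all $n$ we have $\len{p_n}\le r_n/9$, and the height along $p_n$ lies in $[\eta r_n/2,r_n/4]\subseteq[r_n/n,r_n/2]$. Lemma~\ref{lem:sum}, applied in $X$, gives
\[
|s_n-t_n|\le\Theta_n(r_n/3+r_n/20)\le\Theta_nr_n/2 ,
\]
contradicting \eqref{eq:bad}.
\end{proof}

\subsection{Thin paths}

\begin{definition}
Let $\la,L,R\ge1$. A $1$--Lipschitz path is \emph{$(\la,L,R)$--thin} if each subpath $\gamma'$ with domain of length at most $LR$ is a $(\la,R)$--quasi-geodesic with $\theta_{\gamma'}\le1/L$ on $[R,LR]$.
\end{definition}

Subpaths of thin paths are thin. The next two lemmas hold in any geodesic space.

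\begin{lemma}\label{lem:start}
If $\gamma$ is $(\la,L,R)$--thin and is a $(\la',R)$--quasi-geodesic, then $\theta_\gamma\le1/L$ on $[R,LR/(4\la')]$.
\end{lemma}

\begin{proof}
Let $x,y,s,t$ be as in the definition of $\theta_\gamma(r)$, with $r$ in this range. By \eqref{eq:apriori}, $|s-t|\le4\la'r\le LR$. With respect to the subpath between $s$ and $t$, the points $x,y$ have the same heights and still have feet $s,t$. So $|s-t|\le r/L$.
\end{proof}

\begin{lemma}\label{lem:track}
Let $K\ge1$ and let $\gamma$ be $(\la,L,R)$--thin with $L\ge88K^2\la$. Assume that whenever a compact subpath $\gamma'$ is a $(4K\la,R)$--quasi-geodesic, its endpoints are joined by a $(K,R)$--quasi-geodesic in the $5KR$--neighbourhood of $\gamma'$. Then $\gamma$ is a $(4K\la,R)$--quasi-geodesic.
\end{lemma}

\begin{proof}
Otherwise, inside a suitable compact interval, choose $a<b$ with $b-a$ minimal subject to
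\[
d(\gamma(a),\gamma(b))\le(b-a)/(4K\la)-R .
\]
By continuity equality holds, and $\gamma'=\gamma|_{[a,b]}$ is a $(4K\la,R)$--quasi-geodesic. Thinness forces $b-a>LR$.

Let $\beta$ be the quasi-geodesic provided for $\gamma'$. Its domain has length $\ell\le(b-a)/(4\la)$. Cut the domain into $k\le\ell/(11KR)+1$ intervals of length at most $11KR$, and choose feet $a=t_0,\dots,t_k=b$ on $\gamma'$ of the division points. Then $d(\gamma(t_i),\gamma(t_{i+1}))\le21KR$, so $|t_i-t_{i+1}|\le88K^2\la R\le LR$. Thinness improves this to $|t_i-t_{i+1}|\le22K\la R$. Summing,
\[
b-a\le2\la\ell+22K\la R\le(b-a)/2+22K\la R .
\]
Thus $b-a\le44K\la R<LR$, a contradiction.
\end{proof}

\begin{theorem}[Globalization]\label{thm:global}
Let $X$ be unpinched. For every $\la\ge1$ there are $L$ and $c>0$ such that, for all $R\ge1$, every $(\la,L,R)$--thin path $\gamma$ is a $(4\la,R)$--quasi-geodesic with
\begin{equation}\label{eq:decay}
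\theta_\gamma(r)\le(R/r)^c\qquad\text{for all }r\ge R.
\end{equation}
Moreover, $\gamma$ is Morse with a gauge depending only on $c$ and $R$.
\end{theorem}

\begin{proof}
Let $N$ be given by Proposition~\ref{prop:key} for $4\la$. Put $L=\max\{88\la,16\la N\}$ and $c=\log_N2$.

First let $\gamma'$ be any subpath of $\gamma$ that is a $(4\la,R)$--quasi-geodesic. By Lemma~\ref{lem:start}, $\theta_{\gamma'}\le1/L\le1/N$ on $[R,NR]$. For $r\ge NR$ the path $\gamma'$ is a $(4\la,r/N)$--quasi-geodesic. So Proposition~\ref{prop:key} extends the bound $\theta_{\gamma'}\le1/L$ from $[R,2^jNR]$ to $[R,2^{j+1}NR]$, and hence to $[R,\infty)$. A second induction with the same proposition gives $\theta_{\gamma'}(r)\le2^{-k}/L$ for $r\ge N^kR$. This implies \eqref{eq:decay} for $\gamma'$.

If $\gamma'$ is compact, Lemma~\ref{lem:exc}(2) shows that a geodesic between its endpoints lies in its $5R$--neighbourhood. By Lemma~\ref{lem:track} with $K=1$, the whole path $\gamma$ is a $(4\la,R)$--quasi-geodesic. Therefore \eqref{eq:decay} holds for $\gamma$ and all its subpaths.

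Finally, given $K$ and $\ka$, choose $D\ge\max\{R,\ka\}$ with $(R/D)^c\le1/(6K)$. By Lemma~\ref{lem:exc}(2), every $(K,\ka)$--quasi-geodesic from $\gamma(s)$ to $\gamma(t)$ lies in the $5KD$--neighbourhood of $\gamma[s,t]$.
\end{proof}

\subsection{The Morse local-to-global property}

A space is \emph{Morse local-to-global} \cite{RST} if for all $M,\la,\ka$ there is a scale $B$ with the following property. A path whose subpaths with domain of length at most $B$ are $M$--Morse $(\la,\ka)$--quasi-geodesics is itself a Morse quasi-geodesic, with gauge and constants depending only on $M,\la,\ka$.

\begin{proof}[Proof of Theorem~\ref{thmi:mltg}]
Given $M,\la,\ka$, take $L$ from Theorem~\ref{thm:global}. By \eqref{eq:acgh} there is $R\ge\max\{1,\ka\}$ such that every $M$--Morse $(\la,\ka)$--quasi-geodesic has $\theta\le1/L$ on $[R,\infty)$. With $B=LR$, a path as above is $(\la,L,R)$--thin, and Theorem~\ref{thm:global} applies.
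\end{proof}

\section{Weak rank rigidity}\label{sec:wrr}

\subsection{From a cut-point to a periodic thin path}

\begin{proposition}\label{prop:periodic}
Let $G$ act coboundedly on $X$, and assume that some asymptotic cone of $X$ has a cut-point. For every $L\ge1$ there are arbitrarily large $R$ for which there exist a $(1,L,R)$--thin path $\gamma\colon\R\to X$, an element $g\in G$ and $\ell>0$ with $g\gamma(t)=\gamma(t+\ell)$ for all $t$.
\end{proposition}

\begin{proof}
By coboundedness we may take the cone to be $Y=\Con(X,o,d_n)$ with constant basepoint $o$. The group $\Gamma$ of sequences $(g_n)$ with $d(o,g_no)=O(d_n)$ acts transitively on $Y$, so $o$ is a cut-point. For $x\ne o$, let $[x]$ be the component of $Y\setminus\{o\}$ containing $x$.

\begin{claim}\label{cl:g}
There is $g\in\Gamma$ with $go\ne o$ and $[go]\ne[g^{-1}o]$.
\end{claim}

\noindent\textit{Proof of Claim~\ref{cl:g}.}
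Choose $a,b\in\Gamma$ with $[ao]\ne[bo]$. If neither $a$ nor $b$ works, then $[a^{-1}o]=[ao]$ and $[b^{-1}o]=[bo]$. In that case put $g=a^{-1}b$. A geodesic from $ao$ to $bo$ passes through $o$. Its translate by $a^{-1}$ is a geodesic from $o$ to $go$ through $a^{-1}o$, so $[go]=[ao]$. Its translate by $b^{-1}$ shows in the same way that $[g^{-1}o]=[bo]$.
\hfill$\blacksquare$\smallskip

Write $g=(g_n)$ and $\ell_n=d(o,g_no)$. After rescaling $Y$, we may assume that $d_n=\ell_n$ for almost all $n$. Let $\gamma_n$ be the concatenation of the translates, under the powers of $g_n$, of a geodesic from $o$ to $g_no$, parametrized by arc length. The limit $\gamma\colon\R\to Y$ satisfies $\gamma(t+1)=g\gamma(t)$, and $\gamma[0,1]$ is a geodesic from $o$ to $go$.

Put $U^\pm=[g^{\pm1}o]$. We claim that $\gamma(0,j]\subseteq U^+$ for all integers $j\ge1$. This is clear for $j=1$. If it holds for $j$, then $\gamma(1,j+1]\subseteq gU^+$. Since $o\in gU^-$, the connected set $\gamma(0,j+1]$ avoids $o$, and so lies in $U^+$. In the same way $\gamma[-j,0)\subseteq U^-$. Hence, for every integer $i$, the point $\gamma(i)$ separates $\gamma(s)$ from $\gamma(t)$ whenever $s<i<t$. In particular $\gamma$ is a geodesic.

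Let $R_n=2L\ell_n$, and suppose that for almost all $n$ the path $\gamma_n$ is not $(1,L,R_n)$--thin. Translating by a power of $g_n$, we may assume that the domain of an offending subpath $\gamma_n'$ begins in $[0,\ell_n]$. The $\gamma'_n$ then converge to a compact subpath $\gamma'$ of $\gamma$. As $\gamma$ is a geodesic, almost all $\gamma_n'$ are $(1,R_n)$--quasi-geodesics.

So there are points $x_n$ at height $r_n\in[R_n,LR_n]$ over $\gamma_n'$, points $y_n$ with $d(x_n,y_n)\le r_n/2$, and feet $s_n,t_n$ of these with $|s_n-t_n|>r_n/L\ge2\ell_n$. Let $x,y,s,t$ be the limits. The path from $\gamma(s)$ to $x$ to $y$ to $\gamma(t)$ along geodesics meets $\gamma'$ only at its endpoints. But $|s-t|\ge2$, so an integer $i$ lies strictly between $s$ and $t$, and the path must contain $\gamma(i)$. This contradiction shows that almost all $\gamma_n$ are as required.
\end{proof}

\subsection{The dichotomy}

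\begin{theorem}\label{thm:cobounded}
Let $G$ act coboundedly on an unpinched space $X$, and assume that some asymptotic cone of $X$ has a cut-point. Then some $g\in G$ acts as a non-trivial translation on a bi-infinite Morse quasi-geodesic. Moreover, there is $c>0$ with $\Dv(n)\ge n^{1+c}$ for all large $n$, and every asymptotic cone of $X$ has cut-points.
\end{theorem}

\begin{proof}
Take $L$ from Theorem~\ref{thm:global} for $\la=1$, and then $\gamma,g,R$ from Proposition~\ref{prop:periodic}. The path $\gamma$ is a Morse $(4,R)$--quasi-geodesic satisfying \eqref{eq:decay}. By Lemma~\ref{lem:detour}, for $\delta T\ge16R$ every $(\delta,T)$--detour has length at least
\[
\frac{\delta T}{4}\Big(\frac{\delta T}{16R}\Big)^{c}.
\]
After decreasing $c$, this gives the bound on the divergence.

Every asymptotic cone of $X$ is isometric to one of the form $\Con(X,\gamma(0),d_n)$. A path there from $(\gamma(-d_n))$ to $(\gamma(d_n))$ avoiding the basepoint would lift to $(\delta,d_n)$--detours of length $O(d_n)$, for some $\delta>0$. So the basepoint is a cut-point.
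\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
The alternatives exclude each other. If the divergence is not linear, then some cone has a cut-point. Theorem~\ref{thm:cobounded}, applied to a Cayley graph, gives all of (2) except the free subgroup.

By \cite[Corollary I]{RST}, a finitely generated Morse local-to-global group is virtually cyclic, or contains a stable free subgroup of rank two, or has for each gauge $M$ a bound on the length of its $M$--Morse geodesics. Theorem~\ref{thmi:mltg} lets us apply this to $G$, and the Morse element excludes the last option.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:char}]
An unpinched group without Morse elements has linear divergence by Theorem~\ref{thm:cobounded}. Conversely, suppose $\Dv(n)\le Cn+C$. Passing to the limit, any two points $x,y\ne m$ of an asymptotic cone are joined by a path of length at most $Cd(x,y)$ that avoids $m$. So the group is unpinched. It has no Morse element, by \eqref{eq:acgh} and Lemma~\ref{lem:detour}.
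\end{proof}

\subsection{Bounded combings}\label{sec:combings}

A \emph{bounded quasi-geodesic combing} of $X$ assigns to each pair $x,y$ a $(K,K)$--quasi-geodesic $\sigma_{xy}$ from $x$ to $y$, starting at time $0$ and extended constantly after it ends, so that
\[
d(\sigma_{xy}(t),\sigma_{xy'}(t))\le Kd(y,y')+K\qquad\text{for all }t .
\]
The next proof slides the endpoint of a combing line. This method is used in \cite{DSZw} to establish the weak Morse local-to-global property.

\begin{proposition}\label{prop:combing}
Let $X$ have such a combing, and let $\gamma\colon\R\to X$ be $(1,L,R)$--thin with $L\ge256K^3$ and $R\ge K$. Then $\gamma$ is a $(4K,R)$--quasi-geodesic. For $\delta T\ge160K^2R$, every $(\delta,T)$--detour has length at least $\delta LT/(400K^3)-3R$.
\end{proposition}

\begin{proof}
Let $\gamma'$ be a subpath that is a $(4K,R)$--quasi-geodesic, measure heights from $\gamma'$, and put $B=16K^2R$. By Lemma~\ref{lem:start}, $\theta_{\gamma'}\le1/L$ on $[R,B]$. Lemma~\ref{lem:exc} gives two facts about a subpath $\beta$ of a combing line contained in $\{h\le B\}$:
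\begin{itemize}
\item[(a)] if the endpoints of $\beta$ have height at most $R$, then $h\le5KR$ along $\beta$;
\item[(b)] if $h\ge R$ along $\beta$, then $\len\beta\le8KB=128K^3R$.
\end{itemize}

Fix $o\in\gamma'$. We claim that $h\le5KR$ along $\sigma_{ox}$ for every $x\in\gamma'$. This holds for $x=o$, because $\len{\sigma_{oo}}\le K^2$. Moving $x$ along $\gamma'$ by at most $1$ raises the heights along $\sigma_{ox}$ by at most $2K$, and (a) then restores the bound. This proves the claim. By Lemma~\ref{lem:track}, $\gamma$ is a $(4K,R)$--quasi-geodesic. From now on we take $\gamma'=\gamma$.

Put $H=10KR$ and $E=400K^3R/L$. By Lemma~\ref{lem:sum}:
\begin{itemize}
\item[(c)] if a path of length at most $130K^3R$ starts at height $H$ and stays in $\{R\le h\le B\}$, then feet of its endpoints differ by at most $E$.
\end{itemize}
For $x$ with $h(x)\ge H$, let $\tau(x)$ be the first time at which $\sigma_{ox}$ has height $H$, and let $e(x)$ be a foot of $\sigma_{ox}(\tau(x))$.

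Suppose $h(x),h(y)\ge H$ and $d(x,y)\le R$, and say $\tau=\tau(x)\le\tau(y)$. The point $\sigma_{oy}(\tau)$ is within $2KR$ of $\sigma_{ox}(\tau)$, so it has height at least $8KR$. By (a), the line $\sigma_{oy}$ cannot come down to height $R$ between the times $\tau$ and $\tau(y)$. Go from $\sigma_{ox}(\tau)$ to $\sigma_{oy}(\tau)$ along a geodesic, then follow $\sigma_{oy}$ until time $\tau(y)$. By (b) and (c), $|e(x)-e(y)|\le E$.

Suppose next that $h(x)=H$, and let $s$ be a foot of $x$. Comparing with $\sigma_{o\gamma(s)}$, we see that $h\le5KR+KH+K\le B$ along $\sigma_{ox}$. By (a), this line does not come down to height $R$ after time $\tau(x)$. By (b) and (c), $|e(x)-s|\le E$.

By Lemma~\ref{lem:detour}, a $(\delta,T)$--detour has a subpath $p$ in $\{h\ge H\}$ whose endpoints have height $H$ and feet at least $\delta T$ apart. Cutting $p$ into pieces of length at most $R$, we get $\delta T\le E(\len p/R+3)$, as required.
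\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:combing}]
Assume that the divergence is not linear, so that some cone has a cut-point. For every large $L$, Proposition~\ref{prop:periodic} gives a $(1,L,R_L)$--thin path $\gamma_L\colon\R\to X$ in the Cayley graph $X$, with $R_L\ge K$. By Proposition~\ref{prop:combing}, $\liminf\Dv(n)/n$ is at least a fixed multiple of $L$. Hence $\Dv(n)/n\to\infty$.

Given $d_n\to\infty$, choose $L_n\to\infty$ so slowly that $R_{L_n}/d_n\to0$. For no $\delta>0$ do the paths $\gamma_{L_n}$ admit $(\delta,d_n)$--detours of length $O(d_n)$. As in Theorem~\ref{thm:cobounded}, the basepoint of $\Con(X,\gamma_{L_n}(0),d_n)$ is a cut-point.
\end{proof}

\section{Unpinched spaces}\label{sec:examples}

We prove Theorem~\ref{thmi:examples}. In each case we fix a cone $Y$, a point $m\in Y$, and a rectifiable path $p$ in $Y\setminus\{m\}$ from $x$ to $y$. It suffices to join $x$ to $y$ in $Y\setminus\{m\}$ by a path of length at most
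\begin{equation}\label{eq:crit}
C'\,(d(x,m)+d(m,y)),
\end{equation}
with $C'$ independent of $x$ and $y$. Indeed, either a geodesic from $x$ to $y$ avoids $m$, or \eqref{eq:crit} equals $C'd(x,y)$.

\subsection{Navigable path systems}

We use the definitions of \cite[Section 3]{DSZ}. A \emph{path system} $\mc P$ is a family of uniform quasi-geodesic segments, in the usual sense, that is closed under taking subpaths and joins every ordered pair of points. Its members are called \emph{special paths}. They are continuous and satisfy $\len q\le Kd(q^-,q^+)+K$ for a fixed $K\geq1$. An \emph{$n$--polygonal line} is a concatenation of at most $n$ special paths.

If $\mc P$ is \emph{navigable}, then there is $C\ge1$ with the following property, which is all that we use. Let $R\ge C$, and let $\alpha$ be an $n$--polygonal line with $d(\alpha,m)\ge R$ and $d(\alpha^\pm,m)\le2R$. Then the endpoints of $\alpha$ are joined by a path of length at most $CnR$ at distance at least $R/C$ from $m$.

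\begin{lemma}\label{lem:nav}
Let $\mc P$ be navigable and $R\ge C$. If $x,y\in X$ are joined by an $n$--polygonal line at distance at least $R$ from $m\in X$, then they are joined by a path at distance at least $R/C$ from $m$, of length at most
\[
2K(d(x,m)+d(m,y))+C(n+2)R .
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be the part of a special path from $m$ to $x$ after its last point at distance $R$ from $m$. Let $\beta$ be the part of a special path from $y$ to $m$ before its first such point. Adding $\alpha$ and $\beta$ to the given line produces an $(n+2)$--polygonal line. Navigability replaces it by a path $q$, and we take $\alpha^{-1}*q*\beta^{-1}$.
\end{proof}

Now work in a cone $Y$ of $X$ with scaling sequence $d_n$. Subdivide $p$ finely, and join representatives of consecutive division points by special paths. We obtain $N$--polygonal lines from $x_n$ to $y_n$ at distance at least $\eta d_n$ from $m_n$, where $N$ and $\eta>0$ do not depend on $n$. Apply Lemma~\ref{lem:nav} with $R=\eps d_n$, where $0<\eps\le\eta$ and $C(N+2)\eps\le d(x,m)$. The limit path avoids $m$ and satisfies \eqref{eq:crit} with $C'=2K+1$. This proves Theorem~\ref{thmi:examples}(1).

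\begin{remark}
Every biautomatic group has an invariant navigable path system, so the additional assumption in \cite[Example G8]{DSZ} is not needed. A biautomatic structure with uniqueness gives an invariant bounded quasi-geodesic bicombing \cite{ECH}. Any subword $v$ of an accepted word extends to an accepted word $uvu'$ with $u,u'$ no longer than the number of states of the automaton. By two-sided fellow travelling, the path labelled $v$ is uniformly close to the combing line between its endpoints. So the bicombing is quasi-consistent, and \cite[Proposition 1.16]{DSZ} applies.
\end{remark}

\subsection{Coarse median spaces}

A coarse median $\mu\colon X^3\to X$ is coarsely Lipschitz, and satisfies each identity of median algebras up to an error depending only on the identity \cite{Bo}. It therefore makes each cone $Y$ a median algebra in which $\mu$ is $k$--Lipschitz in every variable, for some $k\geq1$.

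Put $u\wedge v=\mu(m,u,v)$, and write $u\le v$ if $u\wedge v=u$. This is a semilattice with least element $m$, and $u\wedge\cdot$ preserves medians.

\begin{lemma}\label{lem:median}
Let $u,u'\in Y\setminus\{m\}$.
\begin{enumerate}
\item If $u\wedge u'\ne m$, then $u,u'$ are joined in $Y\setminus\{m\}$ by a path of length at most $kd(u,u')$.
\item If $u,u'\le z$ for some $z$, then $u,u'$ are joined in $Y\setminus\{m\}$ by a path of length at most $k(2k+1)(d(u,m)+d(u',m))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the retraction $\mu(u,u',\cdot)$ to a geodesic from $u$ to $u'$. The retraction does not fix $m$, so $m$ is not in its image.

For (2), put $j=\mu(u,u',z)$. Then $u\wedge j=\mu(u,u\wedge u',u)=u$, and likewise $u'\wedge j=u'$. Since $\mu(m,m,z)=m$, we have $d(j,m)\le k(d(u,m)+d(u',m))$. Apply (1) to the pairs $u,j$ and $j,u'$.
\end{proof}

Choose points $x=x_0,\dots,x_N=y$ along $p$ with $kd(x_{i-1},x_i)<d(x_i,m)$. Then $v_i=x_{i-1}\wedge x_i\ne m$. The image of a geodesic from $m$ to $v_i$ under $v_i\wedge\cdot$ contains a point $u_i\le v_i$ with $0<d(u_i,m)\le\eps$, for any given $\eps>0$.

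Join $x$ to $u_1$, and $u_N$ to $y$, by Lemma~\ref{lem:median}(1). Join $u_i$ to $u_{i+1}$ by Lemma~\ref{lem:median}(2), with $z=x_i$. For small $\eps$, the resulting path satisfies \eqref{eq:crit} with $C'=k+1$. This proves Theorem~\ref{thmi:examples}(2).

\subsection{Falsification by fellow travellers}

A connected graph has this property if there is $k\ge1$ such that every non-geodesic edge path $k$--fellow travels a strictly shorter edge path with the same endpoints. Iterating, an edge path whose length exceeds the distance between its endpoints by at least $j$ can be shortened by at least $j$ inside its $kj$--neighbourhood. Applying this to lifts, we obtain the following in $Y$.
\begin{itemize}
\item[$(*)$] If $\len q\ge d(q^-,q^+)+s$ and $\eta>0$, then $q^-,q^+$ are joined by a path of length at most $\len q-s$ in the $(ks+\eta)$--neighbourhood of $q$.
\end{itemize}

Parametrize $p$ by arc length on $[0,\ell]$ and put $f(t)=d(m,p(t))>0$. Call $t$ a \emph{peak} if $f(s)\le2f(t)$ whenever $|s-t|\le4f(t)$. From a point $t$ that is not a peak, we can move by at most $4f(t)$ and more than double $f$. Repeating this we reach a peak $t'$, having moved less than $4f(t')$ in total. So the intervals $J_t=(t-4f(t),t+4f(t))$, with $t$ a peak, cover $[0,\ell]$. A minimal finite subcover splits into two families of disjoint intervals. Hence there is a finite set $S$ of peaks with disjoint intervals $J_t$ and $\sum_{t\in S}f(t)\ge\ell/16$.

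For $t\in S$, let $W_t=[a,b]$ be the component containing $t$ of the set of $s\in\overline{J_t}\cap[0,\ell]$ with $f(s)\ge f(t)/4$. These intervals have disjoint interiors. At most one contains $0$, and for that one $f(t)\le4f(0)$. The same holds at $\ell$.

For each of the others, either $b-t=4f(t)$ and $f(b)\le2f(t)$, or $f(b)=f(t)/4$ and $b-t\ge3f(t)/4$. In both cases $b-t\ge f(b)+f(t)/2$, and similarly $t-a\ge f(a)+f(t)/2$. Thus
\[
b-a\ge d(p(a),p(b))+f(t).
\]
By $(*)$, we can shorten $p|_{W_t}$ by $f(t)/(8k)$ while still avoiding $m$. Altogether, $p$ can be shortened inside $Y\setminus\{m\}$ by at least
\[
\frac1{8k}\Big(\frac{\ell}{16}-4d(x,m)-4d(m,y)\Big).
\]
Letting $\ell$ tend to the infimum of the lengths of such paths $p$, we see that this infimum is at most $64(d(x,m)+d(m,y))$. This proves Theorem~\ref{thmi:examples}(3).

\subsection{Conical bicombings}

By bi-Lipschitz invariance, we may assume that $Y$ itself has constant speed geodesics $\sigma_{uv}\colon[0,1]\to Y$ with
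\[
d(\sigma_{uv}(t),\sigma_{u'v'}(t))\le(1-t)d(u,u')+td(v,v').
\]
For $t>0$, the image of $p$ under $z\mapsto\sigma_{mz}(t)$ avoids $m$ and has length at most $t\len p$. Join its endpoints to $x$ and $y$ along $\sigma_{mx}$ and $\sigma_{my}$. For small $t$ this gives \eqref{eq:crit} with $C'=2$, which completes the proof of Theorem~\ref{thmi:examples}.

\section{Contraction and acylindrical hyperbolicity}\label{sec:ah}

Following Sisto \cite{Si}, a quasi-geodesic $\gamma$ is \emph{$\mc P$--contracting} if there are a constant $C_0$ and a map $\pi\colon X\to\gamma$ with two properties. First, $\pi$ moves points of $\gamma$ by at most $C_0$. Second, if $d(\pi x,\pi y)\ge C_0$, then every special path from $x$ to $y$ passes within $C_0$ of $\pi x$ and of $\pi y$.

\subsection{Navigable path systems}

For undirected path systems, the next result follows from \cite[Section 4.1]{DSZ}. We adapt their argument.

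\begin{proposition}\label{prop:navcontr}
If $\mc P$ is navigable, then every Morse quasi-geodesic $\gamma\colon\R\to X$ is $\mc P$--contracting.
\end{proposition}

\begin{proof}
Let $\gamma$ be a $(\la,\ka)$--quasi-geodesic.

\begin{claim}\label{cl:poly}
There are $D,E$ such that, if a $3$--polygonal line $q$ lies in $\{h\ge D\}$ and has endpoints of height $D$, then feet $s,t$ of $q^-,q^+$ satisfy $|s-t|\le E$.
\end{claim}

\noindent\textit{Proof of Claim~\ref{cl:poly}.}
Take $D$ large, and $E$ large compared to $D$. Suppose $|s-t|>E$, and reparametrize $\gamma$ so that $t=-s>0$. Extend $q$ by special paths from $\gamma(-D)$ to $\gamma(s)$, from $\gamma(s)$ to $q^-$, from $q^+$ to $\gamma(t)$, and from $\gamma(t)$ to $\gamma(D)$.

The first and the last of these stay uniformly close to $\gamma[s,-D]$ and $\gamma[D,t]$, because $\gamma$ is Morse. The other two have length at most $KD+K$ and contain a point at distance at least $E/(2\la)-\ka$ from $\gamma(0)$. So the resulting $7$--polygonal line is at distance at least $D/(2\la)$ from $\gamma(0)$. Lemma~\ref{lem:nav} gives a $(1/(2\la C),D)$--detour of length at most $(4K+9C)D$. For large $D$, this contradicts \eqref{eq:acgh} and Lemma~\ref{lem:detour}.
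\hfill$\blacksquare$\smallskip

If $h(x)\le D$, let $\pi x$ be a nearest point to $x$ on $\gamma$. Otherwise choose special paths $\iota_x$ and $\xi_x$ in $\{h\ge D\}$, the first from $x$ to a point of height $D$ and the second from a point of height $D$ to $x$. Let $\pi x$ be a nearest point to $\iota_x^+$. By the claim applied to $\xi_x*\iota_x$, nearest points to $\xi_x^-$ are within $E$ of $\pi x$.

Let $\beta$ be a special path from $x$ to $y$. If $h>D$ along $\beta$, the claim applied to $\xi_x*\beta*\iota_y$ gives $d(\pi x,\pi y)\le2E$. Otherwise, let $z$ be the first point of $\beta$ with $h(z)\le D$. If $z=x$, then $d(z,\pi x)\le D$. If not, the claim applied to $\xi_x$ followed by the part of $\beta$ up to $z$ gives $d(z,\pi x)\le D+2E$. Using $\iota_y$ in the same way, the last point of $\beta$ of height at most $D$ is within $D+E$ of $\pi y$.
\end{proof}

\subsection{Coarse medians}

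Let $X$ be a Cayley graph of a finitely generated group, with a coarse median $\mu$ whose values are vertices. Put
\[
I_C(x,y)=\{z: d(z,\mu(x,y,z))\le C\}.
\]
We use two facts from \cite[Section 3]{FS}. First, for $C$ large, any $x,y$ are joined by a uniform quasi-geodesic $q_{xy}\subseteq I_C(x,y)$. Second, a Morse subset $A$ is quasi-convex for $\mu$: the points $\mu(a,b,z)$, with $a,b\in A$ and $z\in X$, lie at bounded distance from $A$.

\begin{proposition}\label{prop:medcontr}
Let $\mc P$ be a path system on $X$ such that, for some fixed $C$, each special path lies in a set $I_C(x,y)$. Then every Morse quasi-geodesic $\gamma\colon\R\to X$ is $\mc P$--contracting.
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to an error depending only on $\mu$, $C$ and $\gamma$. Since $\gamma$ is Morse, $\gamma[s,u]$ is uniformly Hausdorff close to $q_{\gamma(s)\gamma(u)}$. Hence
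\begin{equation}\label{eq:middle}
\mu(\gamma(s),\gamma(t),\gamma(u))\approx\gamma(t)\qquad\text{for }s\le t\le u .
\end{equation}
The maps $\pi_j=\mu(\gamma(-j),\gamma(j),\cdot)$ are uniformly coarsely Lipschitz and coarsely fix $\gamma(0)$. So $\pi_j(z)$ takes finitely many values for each $z$. Let $\pi$ be the pointwise ultralimit of the $\pi_j$. It is coarsely Lipschitz, takes values near $\gamma$, and coarsely fixes $\gamma$. The identities of median algebras give
\begin{equation}\label{eq:gate}
\pi\mu(x,y,z)\approx\mu(\pi x,\pi y,z)\approx\mu(\pi x,\pi y,\pi z).
\end{equation}

\begin{claim}\label{cl:neck}
There is $D$ such that, if $w\in I_C(x,y)$ and $\pi w$ is at distance at least $D$ from both $\pi x$ and $\pi y$, then $d(w,\pi w)\le D$.
\end{claim}

\noindent\textit{Proof of Claim~\ref{cl:neck}.}
Suppose that $x_n,y_n,w_n$ is a counterexample for $D=n$. Let $Z$ be the set of all sequences in $X$, where $(a_n)$ and $(b_n)$ are identified if $d(a_n,b_n)=o(n)$. Give it the metric $\lim d(a_n,b_n)/n$, which may take the value $\infty$. Then $\mu$ and $\pi$ induce Lipschitz maps on $Z$, the first makes $Z$ a median algebra, and \eqref{eq:gate} holds exactly.

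Let $x,y,w\in Z$ be the given sequences and put $m=\pi w$. The points $w,\pi x,\pi y$ all differ from $m$. The points at finite distance from $m$ form an asymptotic cone $Y$. The map $\pi$ retracts $Y$ onto the limit $\gamma_\omega$ of $\gamma$, which passes through $m$. Define $\wedge$ and $\le$ on $Z$ with respect to $m$.

From $w=\mu(x,y,w)$ we get $w=\mu(w\wedge x,w\wedge y,w)$. So $w\wedge x$ and $w\wedge y$ are not both $m$, say $w\wedge x\ne m$. Also $\pi x\le x$, since $\mu(m,\pi x,x)=\pi\mu(m,x,x)=\pi x$ by \eqref{eq:gate}.

Below every $v\ne m$ in $Z$ there is a point of $Y\setminus\{m\}$: take points of $q_{m_nv_n}$ at distance $\min\{n,d(m_n,v_n)\}$ from $m_n$. So we may choose $u\le w\wedge x$ and $u'\le\pi x$ in $Y\setminus\{m\}$. Both lie below $x$. The proof of Lemma~\ref{lem:median}(2) does not need $z$ to be at finite distance from $m$. It gives a path from $u$ to $u'$ in $Y\setminus\{m\}$.

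By \eqref{eq:gate}, $u'=\mu(m,\pi x,u')=\pi\mu(m,x,u')=\pi u'$, so $u'\in\gamma_\omega$. For $z\le w$ we have $\pi z=\pi\mu(m,w,z)=\mu(m,m,z)=m$. Hence $u\notin\gamma_\omega$, and the image under $u\wedge\cdot$ of a geodesic from $u$ to $m$ meets $\gamma_\omega$ only at $m$. By \eqref{eq:acgh} and Lemma~\ref{lem:hit} with $b=\infty$, every path from $u$ to $\gamma_\omega$ contains $m$. This is a contradiction.
\hfill$\blacksquare$\smallskip

Let $\tau(z)$ be a foot of $\pi z$. We check that $\gamma\circ\tau$ is the required projection. It coarsely fixes $\gamma$. Let $\beta\subseteq I_C(x,y)$ be a special path. By \eqref{eq:middle} and \eqref{eq:gate}, the values of $\tau$ along $\beta$ are at bounded distance from the interval between $\tau(x)$ and $\tau(y)$. They also vary with bounded jumps.

Fix a large constant $E$ and suppose that $|\tau(\beta^-)-\tau(\beta^+)|\ge2E$. Then some $w\in\beta$ has $\tau(w)$ within one jump of the point at distance $E$ from $\tau(\beta^-)$ in the direction of $\tau(\beta^+)$. For large $E$, the point $\pi w$ is at distance at least $D$ from $\pi x$ and $\pi y$. By the claim $d(w,\pi w)\le D$, so $w$ is at bounded distance from $\gamma(\tau(\beta^-))$. The same argument applies at $\beta^+$.
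\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thmi:ah}]
In the first case, let $X$ be the given space and $\mc P$ the given path system. In the second case, $\mu$ is $G$--equivariant up to a uniformly bounded error. Let $X$ be a Cayley graph, and let $\mc P$ consist of all subpaths of $G$--translates of the paths $q_{xy}$. This path system is invariant and satisfies the hypothesis of Proposition~\ref{prop:medcontr}.

In both cases $X$ is unpinched, by Theorem~\ref{thmi:examples}. If the divergence of $G$ is not linear, Theorem~\ref{thm:cobounded} gives $g\in G$ translating a Morse quasi-geodesic. This quasi-geodesic is $\mc P$--contracting, by Proposition~\ref{prop:navcontr} or~\ref{prop:medcontr}.

For a proper action preserving $\mc P$, such an element lies in a virtually cyclic hyperbolically embedded subgroup \cite[Theorem 1.3]{Si}. This subgroup is infinite and proper. So $G$ is acylindrically hyperbolic by \cite[Theorem 1.2]{Os}.
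\end{proof}

\begin{corollary}\label{cor:quadratic}
Let $G$ be a finitely generated group that is coarse median, or quasi-isometric to a geodesic space with a navigable path system. Then the divergence of $G$ is linear or at least quadratic.
\end{corollary}

\begin{proof}
Assume that the divergence is not linear. By Theorems~\ref{thmi:examples} and~\ref{thm:cobounded}, the space carrying the structure contains a Morse $(\la,R)$--quasi-geodesic $\gamma\colon\R\to X$. It is $\mc P$--contracting, where in the coarse median case $\mc P$ consists of the subpaths of the $q_{xy}$.

By \cite[Lemma 2.4]{Si}, there is $k$ such that $d(x,\pi x)\le kh(x)+k$ and the ball of radius $h(x)/k-k$ around $x$ has projection of uniformly bounded diameter. Fix $\delta$, and apply Lemma~\ref{lem:detour} with $D=\eps T$, where $\eps$ is small and $T$ is large. The subpath it provides lies in $\{h\ge\eps T\}$, and the projections of its endpoints are at least $\delta T/(2\la)$ apart. So its length is at least a fixed multiple of $T^2$. Such a bound on detours is preserved by quasi-isometries.
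\end{proof}

\end{document}
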